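\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amsthm,amssymb,cite}
\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{exam}{Example}
\newtheorem{prob}{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title{Analysis and Synthesis of Randomized Truthful Mechanisms Using Cyclic Monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Roberts' theorem describes the deterministic truthful mechanisms for unrestricted quasi-linear valuations. We prove its counterpart for unanimous mechanisms that are truthful in expectation. With $n$ agents and $k\ge3$ alternatives, every such mechanism is an average of weighted welfare maximizers against a unique Schwartz distribution on the simplex of weights. If $k>n$, this distribution is a probability measure, so the mechanism draws the weights at random, independently of the reports, and maximizes weighted welfare. The threshold is exact: whenever $3\le k\le n$, some mechanisms require a signed measure. We also determine which distributions occur. No continuity, symmetry or measurability is assumed.
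\end{abstract}

\section{Introduction and Motivation}

A mechanism chooses one of $k$ alternatives for a group of agents whose valuations are private. Determining which choice rules can be made truthful is a basic problem of economics and algorithm design. For unrestricted valuations and $k\ge3$, the answer depends on whether money and randomness are available. With neither, the surjective truthful rules are dictatorships \cite{Gib73,Sat75}. With randomness alone, the unanimous truthful rules are random dictatorships \cite{Gib77,Hyl80}. With money alone, Roberts' theorem \cite{Rob79} says that the surjective truthful rules maximize a weighted sum of the valuations plus fixed offsets. These are the weighted Vickrey--Clarke--Groves (VCG) rules with offsets.

Roberts' theorem has been given simpler proofs \cite{LMN09,DN09}, related to potentials \cite{JMM08}, and extended to other domains \cite{MS12,CMT13}. These works concern deterministic rules. Regarding lotteries as new alternatives does not reduce the randomized case to them, because valuations of lotteries are linear rather than unrestricted. Truthfulness in expectation can also be more powerful than randomizing over deterministic truthful mechanisms \cite{DD13}. Its limits in machine scheduling were found only recently. After the proof of the Nisan--Ronen conjecture \cite{CKK23}, the works \cite{ACKKS26,WXZ26,Li26} established the lower bound $(n+1)/2$ on the randomized approximation ratio. Those theorems concern one objective on the scheduling domain.

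What is missing is a classification when both money and randomness are allowed. To our knowledge none has been available, even for two agents and three alternatives. The natural guess is that a unanimous rule must be a lottery over weighted VCG rules. We determine exactly when this is true, and what replaces it otherwise.

Our approach follows Sharf and Zelazo \cite{SZ17}, who study networks of agents with vector inputs and outputs. They replace monotonicity by \emph{cyclic monotonicity}, integrate each agent's relation to a convex function using Rockafellar's theorem \cite{Roc66}, and conclude that the interconnection solves a single optimization problem. In a truthful mechanism, each agent's relation between report and lottery is cyclically monotone \cite{Roch87}, and all agents share the same output. We show that the resulting $n$ integral functions can be consistent only if that output comes from weighted optimization. Our contributions are the following.
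\begin{itemize}
\item For $k\ge3$, every unanimous truthful rule is represented by a unique distribution on the simplex of weights (Theorem~\ref{thm:rep}).
\item For $k>n\ge2$, every such rule is a random weighted VCG rule (Theorem~\ref{thm:main}). This fails for every pair with $2\le k\le n$ (Theorem~\ref{thm:signed} and Example~\ref{ex:two}).
\item We characterize the distributions that represent a rule, and construct a rule from each (Theorem~\ref{thm:syn}).
\end{itemize}
Like \cite{Hyl80}, we assume unanimity, which is stronger than the surjectivity in Roberts' theorem. Example~\ref{ex:onto} shows that surjectivity is not enough, and Corollary~\ref{cor:stakes} describes what survives under it.

Section~\ref{sec:model} presents the model and the classical results we use. Section~\ref{sec:analysis} derives the consistency equations, solves them, and proves positivity of the weights. Section~\ref{sec:syn} treats synthesis, and Section~\ref{sec:ex} gives examples. Two technical proofs are in the appendix.

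\paragraph*{Preliminaries}
There are $n\ge2$ agents and $k=d+1$ alternatives. The set of lotteries is $\Delta\subset\R^k$, with vertices $e_a$. We write $H=\{\lambda\in\R^n:\one^T\lambda=1\}$ and $\Lambda=H\cap\R^n_{\ge0}$, and use $\lambda_1,\dots,\lambda_{n-1}$ as coordinates on $H$. For a profile $v=(v_1,\dots,v_n)$ of vectors in $\R^k$, put $v_\lambda=\sum_i\lambda_iv_i$ and $v-y=(v_1-y,\dots,v_n-y)$.

Let $V=\R^k/\R\one$, with norm $\|x\|=\max_ax_a-\min_ax_a$. Unless stated otherwise, we represent elements of $V$ by vectors with $x_k=0$. Lebesgue measure in the coordinates $(x_b-x_a)_{b\ne a}$ does not depend on $a$. The derivative along $e_a$ is $\partial_a$. Let $K_a=\{x:x_a>x_b\ \forall b\ne a\}$, and let $w_a$ be its indicator. Since $K_a$ is the negative orthant in the coordinates above,
\begin{equation}\label{eq:delta}
(-1)^d\Big(\prod_{b\ne a}\partial_b\Big)w_a=\delta_0 .
\end{equation}
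For $\psi\in C_c^\infty(V)$, put $w^\psi=w*\psi$ and $h^\psi(x)=\int\max_a(x_a-y_a)\psi(y)\,dy$, so that $\nabla h^\psi=w^\psi$.

``Distribution'' always means Schwartz distribution, and $\mu[g]$ is the action of $\mu$ on $g$. A compactly supported distribution is determined by its moments. We use the Paley--Wiener--Schwartz theorem \cite[Thm.~7.3.1]{Hor} in the following form. If $E$ is entire on $\mathbb C^p$ and $|E(s)|\le\kappa(1+|s|)^Ne^{\kappa|\mathrm{Re}\,s|}$ for some $\kappa,N$, then $E(s)=\mu[e^{-\lambda^Ts}]$ for a compactly supported distribution $\mu$ on $\R^p$.

\section{Randomized Mechanisms and the Role of Cyclic Monotonicity}\label{sec:model}

\subsection{The Quasi-Linear Model}

A \emph{rule} is a map $f:(\R^k)^n\to\Delta$. It is \emph{truthful} (in expectation) if there are real payment functions $p_i$ such that
\[
v_i^Tf(v)-p_i(v)\ge v_i^Tf(v_i',v_{-i})-p_i(v_i',v_{-i})
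\]
for all $i$, $v$ and $v_i'$. It is \emph{unanimous} if $f(v)=e_a$ whenever $v_i\in K_a$ for all $i$.

\begin{thm}[\cite{Rob79}]
Let $k\ge3$, and let $f$ be truthful with range $\{e_1,\dots,e_k\}$. Then there are $\lambda\in\Lambda$ and $\gamma\in\R^k$ such that $f(v)$ selects a largest entry of $v_\lambda+\gamma$ for every $v$.
\end{thm}

Unanimity forces $\gamma$ to be constant, which suggests the following randomized notion.

\begin{defn}
A rule is a \emph{random weighted VCG rule} if there is a probability measure $\mu$ on $\Lambda$ such that, for every $v$,
\[
f(v)=\int x(\lambda,v)\,d\mu(\lambda),
\]
where $x(\lambda,v)$ is a lottery on the largest entries of $v_\lambda$.
\end{defn}

\begin{prob}\label{prob}
Describe all unanimous truthful rules. In particular, decide whether they are random weighted VCG rules.
\end{prob}

\subsection{The Role of Cyclic Monotonicity}

A map $g:\R^k\to\R^k$ is \emph{cyclically monotone} if $\sum_{l=1}^Ng(x_l)^T(x_l-x_{l-1})\ge0$ for all $N$ and all points $x_1,\dots,x_N=x_0$.

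\begin{thm}[\cite{Roc66,Roch87}]\label{thm:RR}
The following are equivalent for a rule $f$:
\begin{itemize}
\item[i)] $f$ is truthful;
\item[ii)] for all $i$ and $v_{-i}$, the map $v_i\mapsto f(v)$ is cyclically monotone;
\item[iii)] for all $i$ and $v_{-i}$, there is a convex function $U:\R^k\to\R$ with $f(v)\in\partial U(v_i)$ for every $v_i$.
\end{itemize}
\end{thm}

We call $U$ an \emph{integral function} of agent $i$. By ii), averages and pointwise limits of truthful rules are truthful. In particular, every probability measure on $\Lambda$ gives a unanimous truthful rule when ties are broken in a fixed order. Cycles of length two give the following comparison.

\begin{lem}\label{lem:comp}
Let $f$ be truthful. Suppose that $v_i'-v_i\in t_i(z+\xi_i)+\R\one$ for all $i$, where $t_i>0$ and $\|\xi_i\|\le\varepsilon$. Then $z^T(f(v')-f(v))\ge-n\varepsilon$.
\end{lem}
\begin{proof}
Change the reports one at a time, and let $\delta_i$ be the change in $f$ at step $i$. Since $\one^T\delta_i=0$, monotonicity gives $(z+\xi_i)^T\delta_i\ge0$. As $\delta_i$ is a difference of lotteries, $|\xi_i^T\delta_i|\le\varepsilon$. Now sum over $i$.
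\end{proof}

\begin{lem}\label{lem:meas}
The restriction of a truthful rule to $V^n$ is Lebesgue measurable.
\end{lem}
The proof is in the appendix.

\section{Cyclically Monotone Rules and Weighted Optimization}\label{sec:analysis}

Throughout this section, $k\ge3$ and $f$ is truthful and unanimous. We work on $V^n$ until the last step of Theorem~\ref{thm:main}, which returns to arbitrary profiles.

\subsection{Consistency of the Integral Functions}

We separate the common part of the reports from the disagreement between them. Put
\[
z=v_n,\quad u_i=v_i-v_n\ \ (i<n),\quad F(u,z)=f(v),
\]
and $|u|=\max_i\|u_i\|$. For $\lambda\in H$ we have $v_\lambda=z+u_\lambda$, where $u_\lambda=\sum_{i<n}\lambda_iu_i$. From now on $\partial_a$ acts on $z$, and $\partial_{ia}$ is the corresponding derivative in $u_i$.

\begin{prop}\label{prop:cons}
For all $i<n$ and all alternatives $a,b,c$, we have, as distributions,
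\begin{gather}
\partial_{ia}F_b=\partial_{ib}F_a,\qquad\partial_aF_b=\partial_bF_a,\label{eq:curl}\\
\partial_{ia}\partial_bF_c=\partial_{ib}\partial_aF_c.\label{eq:john}
\end{gather}
Moreover, at every point,
\begin{equation}\label{eq:decay}
(\max_az_a-z_c)\,F_c(u,z)\le|u|.
\end{equation}
\end{prop}
\begin{proof}
An integral function satisfies $U(v_i+t\one)=U(v_i)+t$. Hence, for fixed $v_{-i}$, we have $f=\nabla U$ for almost every $v_i\in V$. By Fubini's theorem, $\partial f_b/\partial v_i(a)=\partial f_a/\partial v_i(b)$ on $V^n$. For $i<n$ this is the first identity in \eqref{eq:curl}, and the sum over all $i\le n$ is the second. Therefore
\[
\partial_{ia}\partial_bF_c=\partial_{ia}\partial_cF_b=\partial_c\partial_{ib}F_a=\partial_{ib}\partial_aF_c .
\]

Let $z_a$ be a largest entry of $z$ and let $r>|u|$. Unanimity gives $F(u,re_a)=e_a$. By Lemma~\ref{lem:comp} with $\varepsilon=0$, we get $(re_a-z)^T(e_a-F(u,z))\ge0$. Thus $\sum_c(z_a-z_c)F_c\le r$, which proves \eqref{eq:decay}.
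\end{proof}

Symmetry conditions like \eqref{eq:curl} are familiar in mechanism design \cite{JM01}. The system \eqref{eq:john} is John's ultrahyperbolic system from integral geometry \cite{John38}. Together with $F\ge0$, it strengthens the decay in \eqref{eq:decay} to exact vanishing.

\begin{prop}\label{prop:gap}
Let $C=(k-1)!$. Then $F_c=0$ almost everywhere on the set $\{\max_az_a-z_c>C|u|\}$.
\end{prop}

The proof is in the appendix. Call $u\ne0$ \emph{regular} if $F(u,\cdot)$ is measurable, satisfies the second identity in \eqref{eq:curl} on $V$, and satisfies Proposition~\ref{prop:gap} for almost every $z$. By Fubini's theorem, applied with a countable dense family of test functions, almost every $u$ is regular.

\begin{prop}\label{prop:nu}
For regular $u$, the distribution
\[
\nu_u=(-1)^d\Big(\prod_{b\ne a}\partial_b\Big)F_a(u,\cdot)
\]
does not depend on $a$. It is supported in $\{\|z\|\le C|u|\}$, and $F_a(u,\cdot)=w_a*\nu_u$ for every $a$.
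\end{prop}
\begin{proof}
Independence of $a$ follows from \eqref{eq:curl}. If $\|z\|>C|u|$, choose $a$ with $z_a$ minimal. Then $F_a(u,\cdot)$ vanishes near $z$, and so does $\nu_u$.

Both $F_a(u,\cdot)$ and $w_a$ are supported in translates of $\overline{K_a}$, a convex cone containing no line. Their convolution is therefore defined, and derivatives can be moved from one factor to the other. The last claim now follows from \eqref{eq:delta}.
\end{proof}

\subsection{Connecting Truthful Rules to Weighted Optimization}

For the weighted VCG rule with weights $\lambda$, the distribution $\nu_u$ is the unit mass at $-u_\lambda$. We show that in general it is the image of one fixed distribution under $\lambda\mapsto-u_\lambda$. The argument is modeled on the moment conditions for the Radon transform \cite{Hel}.

\begin{prop}\label{prop:push}
There is a compactly supported distribution $\mu$ on $H$ such that, for almost every $u$,
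\begin{equation}\label{eq:push}
\nu_u[P]=\mu[P(-u_\lambda)]\quad\text{for all }P\in C^\infty(V).
\end{equation}
\end{prop}
\begin{proof}
We use the coordinates $z_1,\dots,z_d$ on $V$. The letter $\kappa$ denotes constants that depend only on $n$ and $k$.

\emph{Step 1: bounds.} Fix $\chi\in C_c^\infty(V)$ equal to $1$ near $\{\|z\|\le C\}$. For regular $u$ and $r\ge|u|$,
\begin{equation}\label{eq:pair}
\nu_u[P]=\int F_k(u,z)\,\partial_1\cdots\partial_d\big(\chi(z/r)P(z)\big)\,dz .
\end{equation}
Thus $u\mapsto\nu_u[P]$ is measurable and locally bounded. For $\theta\in\mathbb C^d$, put $M_m(\theta,u)=\nu_u[(\theta^Tz)^m]$. Take $r=|u|$ and substitute $z=rz'$ in \eqref{eq:pair}. The factor $r^{-d}$ from the derivatives cancels the Jacobian. Since $0\le F_k\le1$, we obtain
\begin{align}
|M_m(\theta,u)|&\le\kappa(1+m)^d(\kappa|\theta||u|)^m,\label{eq:b1}\\
|\nu_u[e^{\theta^Tz}]|&\le\kappa(1+|\theta||u|)^de^{\kappa|\mathrm{Re}\,\theta||u|}.\label{eq:b2}
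\end{align}

\emph{Step 2: moments.} Let $\varphi(u)$ be a test function supported in $\{|u|<r\}$. Test \eqref{eq:john}, with $c=k$, against $\varphi(u)\,\partial_1\cdots\partial_d(\chi(z/r)P(z))$. The cutoff equals $1$ near $\supp\nu_u$, so
\[
\partial_{ia}\,\nu_u[\partial_bP]=\partial_{ib}\,\nu_u[\partial_aP]
\]
as distributions in $u$. Taking $P=(\theta^Tz)^{m+1}$ shows that $M=M_m$ satisfies
\begin{equation}\label{eq:syz}
\theta_b\,\partial_{ia}M=\theta_a\,\partial_{ib}M,\qquad i<n,\ \ a,b\le d.
\end{equation}

Let $\mathcal S_m$ be the space of solutions of \eqref{eq:syz} that are homogeneous polynomials of degree $m$ in $\theta$, with distributions in $u$ as coefficients. Put $\mathcal S_{-1}=\{0\}$, and let $M\in\mathcal S_m$. Because $d\ge2$, for each $a$ we can choose $b\ne a$. Setting $\theta_a=0$ in \eqref{eq:syz} then shows that $\theta_a$ divides $\partial_{ia}M$. By \eqref{eq:syz}, the quotient does not depend on $a$, so we may write $\partial_{ia}M=\theta_aT_iM$. Since $\partial_{ia}M$ solves \eqref{eq:syz}, we have $T_iM\in\mathcal S_{m-1}$. Iterating,
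\[
\partial_{i_1a_1}\cdots\partial_{i_la_l}M=\theta_{a_1}\cdots\theta_{a_l}\,T_{i_1}\cdots T_{i_l}M .
\]

For $l=m+1$ the right side vanishes. So $M_m$ agrees almost everywhere with a polynomial in $u$ of degree at most $m$, and \eqref{eq:b1} forces this polynomial to be homogeneous of degree $m$. For $l=m$, the factor $T_{i_1}\cdots T_{i_m}M_m$ depends on neither $\theta$ nor $u$. Taylor's formula now gives a real homogeneous polynomial $Q_m$ of degree $m$ with
\[
M_m(\theta,u)=Q_m(\theta^Tu),\quad\theta^Tu:=(\theta^Tu_1,\dots,\theta^Tu_{n-1}).
\]
This holds for all $m$ and $\theta$, for every $u$ outside one null set. By continuity, $Q_m(\theta^Tu)$ obeys the bound \eqref{eq:b1} for all $u$.

\emph{Step 3: the distribution.} Every nonzero $s\in\mathbb C^{n-1}$ equals $\theta^Tu$ for some $\theta$ and some real $u$ with
\begin{equation}\label{eq:choice}
|\theta|\le2,\quad|u|\le\kappa|s|,\quad|\mathrm{Re}\,\theta||u|\le\kappa|\mathrm{Re}\,s|.
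\end{equation}
Indeed, put $\varepsilon=|\mathrm{Re}\,s|/|s|$, and take $\theta=(\sqrt{-1},\varepsilon,0,\dots,0)$ and $u_i=(\mathrm{Im}\,s_i,\mathrm{Re}\,s_i/\varepsilon,0,\dots,0)$. If $\varepsilon=0$, take the second entry of $u_i$ to be zero.

By \eqref{eq:b1} and \eqref{eq:choice}, the series $E(s)=\sum_mQ_m(s)/m!$ defines an entire function. For almost every $u$ we have $E(\theta^Tu)=\nu_u[e^{\theta^Tz}]$. By continuity, $E(\theta^Tu)$ obeys the bound \eqref{eq:b2} for all $u$. Hence \eqref{eq:choice} gives $|E(s)|\le\kappa(1+|s|)^de^{\kappa|\mathrm{Re}\,s|}$.

The Paley--Wiener--Schwartz theorem yields a compactly supported $\mu$ on $\R^{n-1}\cong H$ with $E(s)=\mu[e^{-\lambda^Ts}]$. It is real because the $Q_m$ are. The two sides of \eqref{eq:push} are compactly supported distributions that agree on all exponentials, so they are equal.
\end{proof}

A distribution cannot in general be applied to an indicator function. We therefore state the representation after smoothing.

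\begin{defn}
For a compactly supported distribution $\mu$ on $H$ and $\psi\in C_c^\infty(V)$, define the smooth map
\[
R^{\mu,\psi}(v)=\mu[w^\psi(v_\lambda)].
\]
We say that $\mu$ \emph{represents} $f$ if, for every $\psi$,
\begin{equation}\label{eq:rep}
\int f(v-y)\psi(y)\,dy=R^{\mu,\psi}(v)\quad\text{for a.e. }v\in V^n.
\end{equation}
\end{defn}

Letting $\psi$ run through an approximate identity shows that $\mu$ determines $f$ almost everywhere. If $\mu$ is a finite signed measure, Fubini's theorem shows that \eqref{eq:rep} is equivalent to
\begin{equation}\label{eq:cells}
f_a(v)=\mu\{\lambda:v_\lambda\in K_a\}\quad\text{for a.e. }v\text{ and all }a .
\end{equation}
In particular, a random weighted VCG rule is represented by its probability measure, since ties have measure zero for almost every $v$.

\begin{thm}[Representation]\label{thm:rep}
Let $k\ge3$. Every unanimous truthful rule is represented by exactly one compactly supported distribution $\mu$ on $H$. It satisfies $\mu[1]=1$ and $\supp\mu\subseteq\Lambda$.
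\end{thm}
\begin{proof}
By Propositions~\ref{prop:nu} and~\ref{prop:push}, for almost every $u$,
\[
(F_a(u,\cdot)*\psi)(z)=\nu_u[w_a^\psi(z-\cdot)]=\mu[w_a^\psi(z+u_\lambda)].
\]
This is \eqref{eq:rep}. Summing over $a$ gives $\mu[1]=1$. Next, \eqref{eq:delta} implies
\begin{equation}\label{eq:inv}
(-1)^d\Big(\prod_{b\ne a}\partial_b\Big)R_a^{\mu,\psi}(v)=\mu[\psi(v_\lambda)].
\end{equation}
So $f$ determines $\mu[\psi(v_\lambda)]$ for all $\psi$ and $v$. Taking $v_i=s_ie_1$, it determines $\mu[g(\lambda^Ts)]$ for all smooth $g$ and all $s\in\R^n$. This gives all moments of $\mu$, and proves uniqueness.

It remains to locate the support. Put $s_*=\min_is_i$. Suppose first that $s_*>0$, and let $v_i=s_ie_1$. If $\psi$ is supported in $\{\|y\|<s_*\}$, unanimity makes $R^{\mu,\psi}$ constant near $v$. By \eqref{eq:inv}, $\mu[g(\lambda^Ts)]=0$ for all $g\in C_c^\infty((-s_*,s_*))$.

For arbitrary $s$, apply this to $s+\tau\one$ and $g(\cdot-\tau)$, with $\tau$ large. Since $\mu$ has compact support, we get
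\begin{equation}\label{eq:half}
\mu[g(\lambda^Ts)]=0\quad\text{whenever }\supp g\subset(-\infty,s_*).
\end{equation}

We finish with an argument of Strichartz \cite{Str82}. Fix an agent $i$, a multi-index $\alpha$ and $g_0\in C_c^\infty((-\infty,0))$. Let $g$ be the $|\alpha|$-fold primitive of $g_0$ that vanishes to the right of $\supp g_0$. Then \eqref{eq:half} holds for all $s$ near the $i$-th unit vector. Differentiating in $s$ there gives $\mu[\lambda^\alpha g_0(\lambda_i)]=0$. All moments of $g_0(\lambda_i)\mu$ therefore vanish. Hence $\mu=0$ on $\{\lambda_i<0\}$.
\end{proof}

\begin{cor}\label{cor:scale}
Let $k\ge3$ and let $f$ be unanimous and truthful. For each $t>0$, we have $f(tv)=f(v)$ almost everywhere. Also, $f_a=0$ almost everywhere on the set of profiles where all agents strictly prefer some common lottery to $a$.
\end{cor}
\begin{proof}
Since $w(tx)=w(x)$, the distribution that represents $f$ also represents $v\mapsto f(tv)$. For the second claim, let $v$ be such a profile and let $\psi$ have small support. Then $w_a^\psi(v'_\lambda)=0$ for $v'$ near $v$ and $\lambda$ near $\Lambda$. So $R_a^{\mu,\psi}$ vanishes near $v$.
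\end{proof}

\subsection{Positivity of the Weights}

An alternative wins on a set of weights cut out by $k-1$ inequalities. When $k>n$, this set can be an arbitrarily small simplex in $H$. Nonnegativity of probabilities then forces $\mu\ge0$.

\begin{thm}[Randomized Roberts Theorem]\label{thm:main}
Let $k>n\ge2$. Every unanimous truthful rule is a random weighted VCG rule, for a unique probability measure $\mu$ on $\Lambda$.
\end{thm}
\begin{proof}
Let $\mu$ be given by Theorem~\ref{thm:rep}. By \eqref{eq:rep} and continuity, $R_k^{\mu,\psi}(v)\ge0$ for all $v$ and all $\psi\ge0$.

Take $v_i=-e_i$ for $i\le n$. For $y\in V$, write $(y_1,\dots,y_n)=t\one-\eta$ with $\eta\in H$ and $t\in\R$. If $t>0$ and $y_b>0$ for $n<b<k$, then
\[
v_\lambda-y\in K_k\iff\lambda-\eta\in tT,
\]
where $T=\{x\in\R^n:\one^Tx=0,\ x_i>-1\ \forall i\}$ is a bounded simplex. Choose
\[
\psi(y)=g(\eta)\,g_1(t)\,g_2(y_{n+1},\dots,y_{k-1}),
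\]
with nonzero, nonnegative test functions as factors. We require $g_1$ and $g_2$ to be supported where their arguments are positive, and omit $g_2$ if $k=n+1$. Then $w_k^\psi(v_\lambda)$ is a positive multiple of
\[
\int g_1(t)\int_{tT}g(\lambda-x)\,dx\,dt .
\]
After normalization, this converges to $g$ in $C^\infty$ as $\supp g_1$ shrinks to $0$. Hence $\mu[g]\ge0$ for all test functions $g\ge0$. So $\mu$ is a probability measure on $\Lambda$, and \eqref{eq:cells} holds.

Finally, fix any $v\in(\R^k)^n$ and $z\in\R^k$. For $\varepsilon>0$, choose $v^\varepsilon\in V^n$ at which \eqref{eq:cells} holds, such that
\[
v_i^\varepsilon\in v_i+\varepsilon(z+\xi_i)+\R\one,\qquad\|\xi_i\|\le\varepsilon .
\]
This is possible because these profiles form a set of positive measure. Lemma~\ref{lem:comp} gives $z^Tf(v)\le z^Tf(v^\varepsilon)+n\varepsilon$.

Let $S(\lambda)$ be the set of maximizers of $v_\lambda$. For each $\lambda$ and all small $\varepsilon$, the maximizers of $v^\varepsilon_\lambda$ lie in $S(\lambda)$. Letting $\varepsilon\to0$ along a sequence, Fatou's lemma gives
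\[
z^Tf(v)\le\sum_S\mu\{\lambda:S(\lambda)=S\}\max_{a\in S}z_a .
\]
The right side is the support function of the compact convex set $\sum_S\mu\{\lambda:S(\lambda)=S\}\operatorname{conv}\{e_a:a\in S\}$. Since $z$ is arbitrary, $f(v)$ belongs to this set, as required.
\end{proof}

Under a range condition weaker than that of Roberts, the theorem describes the rule when the stakes are large.

\begin{cor}\label{cor:stakes}
Let $k>n$, and let $f$ be any truthful rule with $\sup_vf_a(v)=1$ for every $a$. Then every pointwise cluster point of the rules $v\mapsto f(tv)$, as $t\to\infty$, is a random weighted VCG rule.
\end{cor}
\begin{proof}
Cluster points exist by Tychonoff's theorem, and they are truthful by Theorem~\ref{thm:RR}. We check unanimity. For $x\in K_a$, let $q(x)=\|x\|/(x_a-\max_{b\ne a}x_b)$. If lotteries $p,p'$ satisfy $x^T(p'-p)\ge0$, then $1-p_a'\le q(x)(1-p_a)$.

Let $v_i\in K_a$ for all $i$, and let $v'$ be any profile. For large $t$, move from $v'$ to $tv$ one agent at a time. This gives
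\[
\limsup_{t\to\infty}\,(1-f_a(tv))\le(1-f_a(v'))\prod_iq(v_i).
\]
The infimum of the right side over $v'$ is zero.
\end{proof}

\section{Synthesis of Truthful Rules From Weight Distributions}\label{sec:syn}

We now find the distributions that arise in Theorem~\ref{thm:rep}. This completes the description of unanimous truthful rules, up to null sets, for every $k\ge3$. The Jacobian of $R^{\mu,\psi}$ with respect to $v_i$ is the symmetric matrix
\[
L_i^\psi(v)=\mu[\lambda_i\nabla^2h^\psi(v_\lambda)],\qquad L_i^\psi(v)\one=0.
\]

\begin{thm}[Synthesis Criterion]\label{thm:syn}
Let $k\ge3$. A compactly supported distribution $\mu$ on $H$ represents a unanimous truthful rule if and only if
\begin{itemize}
\item[i)] $\supp\mu\subseteq\Lambda$ and $\mu[1]=1$;
\item[ii)] $L_i^\psi(v)$ is positive semi-definite for all $i$, $v$ and $\psi\ge0$.
\end{itemize}
For $k>n$, these are exactly the probability measures on $\Lambda$.
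\end{thm}
\begin{proof}
Condition i) is necessary by Theorem~\ref{thm:rep}. For $\psi\ge0$, the left side of \eqref{eq:rep} is monotone in $v_i$. By continuity so is $R^{\mu,\psi}$, which gives ii).

Conversely, assume i) and ii), and let $\psi\ge0$ have integral one. The function $\Phi(z)=\mu[h^\psi(v_\lambda+z)]$ on $\R^k$ is convex, since its Hessian is $\sum_iL_i^\psi(v+z)$. All derivatives of $h^\psi$ of positive order are bounded, and $\mu[1]=1$. Hence $\Phi(z)-\max_az_a$ is bounded. It follows that $z^T\nabla\Phi(0)\le\max_az_a$ for all $z$, that is, $R^{\mu,\psi}(v)=\nabla\Phi(0)\in\Delta$. By ii), $R^{\mu,\psi}$ is the gradient of a convex function of each $v_i$. It is therefore a truthful rule.

Let $\psi_m$ be an approximate identity with shrinking supports, and put $f_m=R^{\mu,\psi_m}$. A subsequence converges weakly-$*$ in $L^\infty(V^n)$ to some $\bar f$. Passing to the limit in
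\[
\int f_m(v-y)\psi(y)\,dy=R^{\mu,\psi_m*\psi}(v)
\]
shows that $\bar f$ satisfies \eqref{eq:rep}. Taking $\psi=\psi_m$ in \eqref{eq:rep} then gives $f_m\to\bar f$ in $L^1_{\rm loc}$.

Pass to a subsequence that converges almost everywhere, and let $f$ be a pointwise cluster point of it. Then $f$ is truthful and equals $\bar f$ almost everywhere. If $v_i\in K_a$ for all $i$, then for large $m$ we have $w^{\psi_m}(v_\lambda)=e_a$ for all $\lambda$ near $\Lambda$. So $f(v)=e_a$ by i), and $f$ is unanimous.

Probability measures on $\Lambda$ satisfy i) and ii) because $h^\psi$ is convex. The last claim thus follows from Theorem~\ref{thm:main}.
\end{proof}

\section{Examples of Truthful Rules}\label{sec:ex}

\subsection{Rules with Signed Weights}

When $k\le n$, a small region of negative weight can be hidden by the positive weight around it.

\begin{thm}\label{thm:signed}
Let $3\le k\le n$. Some unanimous truthful rule is represented by a signed measure with a nonzero negative part. This rule does not agree almost everywhere with any random weighted VCG rule.
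\end{thm}
\begin{proof}
Let $\sigma$ be Lebesgue measure on $\Lambda$, and put
\begin{gather*}
B=\{\lambda\in\Lambda:\lambda_j<1.1\lambda_l\ \ \forall j,l\},\\
\mu_0=2^n\sigma|_{\Lambda\setminus B}-\sigma|_B .
\end{gather*}
Let $Z\subseteq\R^n$ be a measurable cone. Suppose that $Z+\rho\subseteq Z$ for some $\rho\ne0$ with $\rho_i=0$. We claim that
\begin{equation}\label{eq:hide}
\mu_0(Z\cap\Lambda)\ge\big((4/3)^n-1\big)\,\sigma(Z\cap B).
\end{equation}

Use the chart $x_j=\lambda_j/\lambda_i$, $j\ne i$. In it, $\sigma$ has density proportional to $(1+\sum_jx_j)^{-n}$, and $B$ lies in the cube $(0.9,1.1)^{n-1}$. Scale $\rho$ so that $\max_j|\rho_j|=1/4$. Translation by $\rho$ maps $Z\cap B$ into $Z\cap(0.65,1.35)^{n-1}$, and outside the first cube. It multiplies the density by at least $(0.9/1.35)^n=(2/3)^n$. This proves \eqref{eq:hide}. Taking $Z=\R^n$ shows that $\mu_0(\Lambda)>0$, so we may set $\mu=\mu_0/\mu_0(\Lambda)$.

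Let $G_a(v)=\mu\{\lambda:v_\lambda\in K_a\}$. If $v_i(b)$ is raised by $t>0$, where $b\ne a$, then $G_a$ decreases by $\mu(Z\cap\Lambda)$, where
\[
Z=\{\lambda\in\R^n:v_\lambda\in K_a,\ v_\lambda(b)+t\lambda_i\ge v_\lambda(a)\}.
\]
Pick $c\notin\{a,b\}$. Impose on $\rho\in\R^n$ the equations $\rho_i=0$ and $v_\rho(a')=v_\rho(a)$ for all $a'\notin\{a,c\}$. These are $k-1<n$ linear equations, so they have a nonzero solution. Choose its sign so that $v_\rho(a)\ge v_\rho(c)$. Then $Z+\rho\subseteq Z$, and \eqref{eq:hide} gives $\mu(Z\cap\Lambda)\ge0$.

Thus $G_a$ is nonincreasing in $v_i(b)$. For $\psi\ge0$, the same holds for $R_a^{\mu,\psi}(v)=\int G_a(v-y)\psi(y)\,dy$. So $L_i^\psi(v)$ is symmetric, with zero row sums and nonpositive off-diagonal entries. It is a weighted graph Laplacian, and hence positive semi-definite. Theorem~\ref{thm:syn} provides the rule. The last claim follows from the uniqueness in Theorem~\ref{thm:rep}.
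\end{proof}

\subsection{Necessity of the Remaining Assumptions}

\begin{exam}\label{ex:two}
Let $k=2$ and $x_i=v_i(1)-v_i(2)$. Choose alternative $1$ exactly when $x_1^3+x_2+\dots+x_n>0$. This rule is unanimous. It is monotone in each $x_i$, and hence truthful. Halving the profile changes the outcome on a neighborhood of $x=(1,-1/2,0,\dots,0)$. By the proof of Corollary~\ref{cor:scale}, no distribution represents it.
\end{exam}

\begin{exam}\label{ex:onto}
Let $k=3$. Agent $1$ may select any alternative, or the uniform lottery together with a payment of $1$, and the other agents are ignored. This rule is truthful, and it selects each alternative with certainty at some profile. Near $v_1=(2,0,0)$ it returns $e_1$, while near $v_1=(2,3/2,0)$ it returns the uniform lottery. So raising $v_1(2)$ increases the probability of alternative $3$ on an open set of profiles. This cannot happen for a lottery over weighted VCG rules, even with offsets.
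\end{exam}

\section{Conclusion}

We have resolved Problem~\ref{prob}. For $n\ge2$ agents and $k\ge2$ alternatives, all unanimous truthful-in-expectation rules are random weighted VCG rules if and only if $k>n$. For every $k\ge3$, these rules correspond, up to null sets, to the distributions on the weight simplex that satisfy Theorem~\ref{thm:syn}. The proof integrates each agent's cyclically monotone relation and uses the fact that all the integral functions share one gradient.

We have not classified rules that violate unanimity, for which Corollary~\ref{cor:stakes} gives only asymptotic information. Another direction is to solve the consistency equations on restricted domains, such as combinatorial auctions.

\appendix

We first prove measurability, and then the vanishing property on which Section~\ref{sec:analysis} rests.

\begin{proof}[Proof of Lemma~\ref{lem:meas}]
Fix $a$ and $\varepsilon\in(0,1)$. Consider the open convex cone
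\[
\mathcal C=\{t(e_a+\xi):t>0,\ \|\xi\|<\varepsilon\}^n\subset V^n,
\]
and put $g(v)=\sup\{f_a(v-x):x\in\mathcal C\cup\{0\}\}$. By Lemma~\ref{lem:comp}, $f_a\le g\le f_a+n\varepsilon$.

Each superlevel set $Y$ of $g$ satisfies $Y+\mathcal C\subseteq Y$. Hence $\overline Y+\mathcal C$ lies in the interior of $Y$. A line parallel to a fixed vector of $\mathcal C$ therefore meets $\partial Y$ at most once. The closed set $\partial Y$ is thus null, and $Y$ is measurable. So $f_a$ is a uniform limit of measurable functions.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
We prove the following statement by induction on $\ell=1,\dots,k-1$. If $S$ is a set of $\ell$ alternatives and $c\notin S$, then $F_c=0$ almost everywhere on
\begin{equation}\label{eq:gap}
\Big\{\min_{a\in S}z_a-\max_{b\notin S}z_b>(\ell-1)!\,|u|\Big\}.
\end{equation}
This suffices. If $\max_az_a-z_c>(k-1)!\,|u|$, then two consecutive sorted entries of $z$, between the top and $z_c$, differ by more than $(k-2)!\,|u|$. We take $S$ to be the set above that gap.

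For $\ell=1$ the statement is unanimity. Let $\ell\ge2$, fix $r>0$ and $o\in S$, and put $D=(\ell-2)!\,r$. Normalize $z_o=0$ and $u_i(o)=0$. Write $x=(z_a)_{a\in S\setminus\{o\}}$ and $q=(z_b)_{b\notin S}$, and consider the convex open set
\[
O=\{(u,q):|u|<r,\ \ q_b<-(\ell-1)D\ \ \forall b\notin S\}.
\]

\emph{Step 1: compact support in $x$.} Let $(u,q)\in O$, and suppose that the entries of $z$ on $S$ span more than $(\ell-1)D$. Sort them in decreasing order. Let $S'$ be the set above the first gap that exceeds $D$. Then $|S'|<\ell$ and
\[
\min_{a\in S'}z_a\ge\max_{a\in S}z_a-(\ell-2)D\ge-(\ell-2)D .
\]
So the entries on $S'$ exceed all other entries of $z$ by more than $D$. By induction, $F_c=0$ at almost every such point. Over $O$, the function $F_c$ is therefore essentially supported in a fixed compact set of values of $x$. Hence
\[
M(u,q)=\int F_c\,dx
\]
is a bounded nonnegative function on $O$.

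\emph{Step 2: invariance of $M$.} Let $i<n$, $a\in S\setminus\{o\}$ and $b\notin S$. Integrate \eqref{eq:john} over $x$. Its right side is a derivative in $x_a$, so it integrates to zero. This gives $\partial_b\partial_{ia}M=0$ on $O$.

For a test function $\varphi$ on $O$, it follows that
\[
\int M(u,q-t\one)\,\partial_{ia}\varphi(u,q)\,du\,dq
\]
does not depend on $t\ge0$. By \eqref{eq:decay}, $F_c\le r/t$ at the points involved, so the integral tends to zero as $t\to\infty$. Thus $\partial_{ia}M=0$. Since $O$ is convex, $M$ agrees almost everywhere with a function that does not depend on the variables $u_i(a)$, $a\in S$.

\emph{Step 3: evaluation of $M$.} Replacing these variables by zero does not increase $|u|$. So every nonempty section of $O$ in these variables contains a neighborhood of the origin.

Suppose that $|u_i(a)|<\varepsilon$ for all $i$ and all $a\in S$. Suppose also that the largest entry of $z$ on $S$ exceeds the second largest by more than $2\varepsilon$. That entry is nonnegative, while $q_b<-r$ for all $b\notin S$. The corresponding alternative is then the unique favorite of every agent, and $F_c=0$. The remaining values of $x$ in the compact set of Step~1 have measure at most $\kappa\varepsilon$, with $\kappa$ depending only on $r$ and $\ell$.

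By Step~2, $M\le\kappa\varepsilon$ almost everywhere on $O$, for every $\varepsilon>0$. So $M=0$. Since $F_c\ge0$, we get $F_c=0$ for almost every $(u,q)\in O$ and almost every $x$. Every point of \eqref{eq:gap} is covered by some rational $r$, which completes the induction.
\end{proof}

\end{document}
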